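\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\ecc}{\mathsf e}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Breakdown of Brown's family]{Breakdown of Brown's family: Existence of resonance gaps for long-period Trojan orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study the long-period orbits around the Lagrange point $L_4$ of the planar circular restricted three-body problem with mass ratio $\mu$. Brown conjectured in 1911 that they form a single family of tadpole-shaped curves, which grows until it reaches $L_3$. Formal and numerical work has long indicated that resonances with the orbital frequency prevent this. We prove that they do, for all $0<\mu\ll1$. In any compact part of the tadpole region, every such resonance opens a gap, and the nearly circular tadpoles split into at least $c\mu^{-1/2}$ separate families. A family of simple closed orbits that emanates from $L_4$ with the long period stays within a distance $\OO(\mu^{1/4})$ of $L_4$. We also show that the resonant coefficient of the normal form at $L_4$ is nonzero at every $k:1$ resonance with $k$ large. The gaps are exponentially small. We bound them from above and below, uniformly down to zero amplitude, by continuing solutions towards a collision in complex time. The lower bound reduces to a positivity property of Hill's problem and needs no computer assistance.
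\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the planar circular restricted three-body problem. In a rotating frame, with the mass $1-\mu$ at $q=0$ and the mass $\mu$ at $q=1$, the Hamiltonian is
\begin{equation}\label{H}
H=\frac12|p|^2-\im(\bar qp)-\frac1{|q|}+\mu H_1,\qquad H_1=\frac1{|q|}+\re q-\frac1{|q-1|},
\end{equation}
where $q,p\in\mathbb C$ and $0<\mu\ll1$. The Lagrange point $L_4$ at $q=e^{i\pi/3}$ is elliptic, with frequencies
\[
\omega_1=1+\OO(\mu),\qquad \omega_2=\sqrt{27\mu/4}\,(1+\OO(\mu)).
\]
The motion nearby, of which the Trojan asteroids are the standard example, is therefore a slow libration combined with a fast epicycle. If the epicycle is neglected, the librations are closed curves around $L_4$, known as tadpoles, and they are bounded by a separatrix through $L_3$. Brown \cite{Brown} conjectured that the exact problem has the same structure: the long-period orbits that emanate from $L_4$ form one family of growing tadpoles, which ends in an orbit doubly asymptotic to $L_3$.

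The tadpoles fill a normally elliptic slow manifold, and a resonance occurs whenever their period is close to $2\pi k$, $k\in\mathbb N$. Deprit and Henrard \cite{DH} found numerically that the long-period family does not pass these resonances. Instead, its orbits develop loops, and it ends on a multiply covered short-period orbit. Larger tadpoles lie on separate families, called bridges; see also \cite{Hen83,Hen02}. Garfinkel \cite{Gar} constructed a formal solution, in which a Fourier coefficient is divided by the resonant divisor, and concluded that the conjecture fails. However, this coefficient is exponentially small as $\mu\to0$. It is smaller than the terms neglected at any finite order, so the formal argument does not show that the resonant forcing is nonzero.

There are three groups of rigorous results. First, the local theory \cite{Hen70,MP,Schmidt} describes the families near $L_4$ when $\mu$ is close to one fixed resonant value, under nondegeneracy conditions on the normal form. Second, Gelfreich and Lerman \cite{GL} proved, for general analytic slow-fast systems with two degrees of freedom, that a normally elliptic slow manifold filled with periodic orbits persists outside exponentially small gaps. They also derived the normal form of a gap. Whether the gaps are open in a given system is a separate question. Third, Baldom\'a, Giralt and Guardia \cite{BGG1,BGG2} computed the exponentially small splitting of the separatrices of $L_3$. Its Stokes constant was shown to be nonzero, with computer assistance, in \cite{BCGG}. These works exclude the terminal orbit of Brown's family for small $\mu$, but they do not describe the family itself. To our knowledge, it has not been proved for all small $\mu$ that the family breaks, or where it does so. This is what we do here.

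\subsection{Setting}
Throughout, we put
\[
\eps=\sqrt\mu,\qquad m=\mu^{1/3}=\eps^{2/3}.
\]
We use the osculating elements of the Kepler problem $\mu=0$: the semi-major axis $L^2$, the angular momentum $G$, the eccentricity $\ecc$, the mean longitude $\lambda$ and the longitude of the pericenter $\varpi$. The Poincar\'e variables $\lambda$, $\Lambda=L-1$, $z=\sqrt{L-G}\,e^{-i\varpi}$, $w=\bar z$ are analytic near circular orbits. Up to a constant,
\[
H=zw-\tfrac32\Lambda^2+2\Lambda^3+\OO(\Lambda^4)+\mu H_1,
\]
and the equations are $\dot\lambda=H_\Lambda$, $\dot\Lambda=-H_\lambda$, $\dot z=iH_w$, $\dot w=-iH_z$. Moreover, $\ecc=\sqrt2|z|(1+o(1))$ as $(\Lambda,z)\to0$, and
\begin{equation}\label{q}
q=e^{i\lambda}(1+2\Lambda)+\tfrac1{\sqrt2}(e^{2i\lambda}z-3w)+\OO(|(\Lambda,z,w)|^2).
\end{equation}
The slow variable is $x=(x_1,x_2)=(\lambda,\Lambda/\eps)$. Let
\[
s(\lambda)=2\sin\frac\lambda2,\qquad U(\lambda)=\frac1s+\frac{s^2}2-\frac32,\qquad h(x)=\frac32x_2^2+U(x_1).
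\]
To leading order, $x$ follows the vector field
\[
F(x)=(-3x_2,U'(x_1))
\]
in the slow time $\eps t$. The tadpole region is $\mathcal T=\{h<1,\ 0<x_1<\pi\}$. Here $h=0$ corresponds to $L_4$ and $h=1$ to the separatrix of $L_3$. Let $2\pi\ell(h)$ be the period of $F$ on the level $h$.

\begin{lemma}\label{twist}
The function $\ell$ is analytic on $[0,1)$, with $\ell(0)=\sqrt{4/27}$ and $\ell'>0$.
\end{lemma}
\begin{proof}
Write $U=u^2$ with $u=(s-1)\sqrt{(s+2)/(2s)}$, and let $f=d\lambda/du$. Then $2\pi\sqrt6\,\ell(h)=\int_0^{2\pi}f(\sqrt h\sin\varphi)\,d\varphi$, so it suffices to show that $f_{uu}>0$. We have
\[
f=\frac{2\sqrt2\,s^{3/2}}{\sqrt{2-s}\,(s^2+s+1)},\qquad f_u=\frac{4s^2\sqrt{s+2}\,(s^3-s^2+3)}{(2-s)^{3/2}(s^2+s+1)^3},
\]
and
\[
\frac{d}{ds}\log f_u=\Big[\frac2s+\frac3{2(2-s)}-\frac{3(2s+1)}{s^2+s+1}\Big]+\Big[\frac1{2(s+2)}+\frac{3s^2-2s}{s^3-s^2+3}\Big].
\]
For $0<s<2$ the brackets are at least $\frac74+\sqrt3-2\sqrt3>0$ and $\frac18-\frac9{77}>0$, respectively.
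\end{proof}

\subsection{Main result}
Let $h_1\in(0,1)$ and $\eta>0$. We denote by $\mathcal P$ the set of nonconstant periodic solutions of \eqref{H}, with minimal period $T=2\pi N$, that satisfy
\begin{equation}\label{P}
x\in\mathcal T,\qquad h(x)\le h_1,\qquad \ecc\le\eta\mu^{1/3},\qquad |\eps N-\ell(h(x))|\le\eta
\end{equation}
at all times. The last condition says that the orbit closes after one libration. The topology of $\mathcal P$ is given by the initial condition and the period. The radial width of a tadpole is $\OO(\sqrt\mu)$, so \eqref{P} allows epicycles that are much wider than the tadpoles.

\begin{thm}\label{main}
Fix $h_1\in(0,1)$, and then $\eta>0$ small enough. There is a $C>0$ such that the following holds for all $0<\mu\ll1$.
\begin{enumerate}
\item[(i)] For every connected subset of $\mathcal P$, there is an integer $k$ such that
\[
k-C\sqrt\mu\le N\le k+1+C\sqrt\mu
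\]
on this subset. Moreover, $h$ varies by at most $C\sqrt\mu$ over all of its orbits.
\item[(ii)] For every integer $k$ with $\ell(0)/\eps+1\le k\le\ell(h_1)/\eps-C$, there is a compact connected set $\mathcal B_k\subset\mathcal P$ that contains an orbit with $N=k+\frac12+\OO(\mu^{1/6})$ and $\ecc=\OO(\mu^{5/6})$. It also contains two orbits with $\ecc\ge\frac12\eta\mu^{1/3}$, one with $N=k+\OO(\sqrt\mu)$ and one with $N=k+1+\OO(\sqrt\mu)$.
\end{enumerate}
\end{thm}

By (i), the sets $\mathcal B_k$ lie in different components of $\mathcal P$. Each of them follows the tadpoles between two consecutive resonances, and turns towards large epicycles at both. Since the theorem is uniform down to $h=0$, it has the following consequence for Brown's conjecture.

\begin{corollary}\label{brown}
There is a $C>0$ such that the following holds for all $0<\mu\ll1$. Consider a continuous family of periodic solutions $u_\tau$, $\tau\in(0,1]$, with continuous minimal periods $T_\tau$. Suppose that $u_\tau\to L_4$ and $T_\tau\to2\pi/\omega_2$ as $\tau\to0$. If some member leaves the disc $|q-e^{i\pi/3}|\le C\mu^{1/4}$, then an earlier member traces a regular curve in this disc with turning number $-k$, where $|k-1/\omega_2|\le2$. In particular, if all members trace simple closed curves, then they all lie in the disc.
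\end{corollary}

The proof also verifies the condition on the resonant term in the local theory, for all $k:1$ resonances of high order.

\begin{corollary}\label{nf}
Let $\mu_k$ be the mass ratio with $\omega_1=k\omega_2$. For all sufficiently large $k$, the resonant monomials of degree $k+1$ in the Birkhoff normal form at $L_4$, $\mu=\mu_k$, have nonzero coefficients.
\end{corollary}

To prove Theorem \ref{main}, we reduce the periodic problem near $N=k$ to an equation of the form $\Omega A+c_{01}+\dots=0$. Here $A$ is the complex amplitude of the epicycle and $\Omega$ is a real detuning. If $c_{01}$ dominates the omitted terms, then $\Omega$ cannot vanish, and no family crosses the resonance. Thus we need a lower bound on the exponentially small $c_{01}$. We also need upper bounds on the omitted terms, with the same exponent and prefactor, for amplitudes $A$ that are not exponentially small.

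We obtain both by comparing solutions on the two sides of a complex singularity. This strategy goes back to Lazutkin, see \cite{Gel}. It was used for $L_3$ in \cite{BGG1,BGG2}, where the singularity is also a collision with the small primary and the relevant scale is also $\mu^{1/3}$. Our Proposition \ref{hill} plays the role of the computer-assisted result in \cite{BCGG}, which we do not use. We prove it by a sign argument; such arguments have been used for other Stokes constants, for example in \cite{AM,Suris}. Near the equilibrium, we divide the slow bifurcation function by the amplitude, as is done for the singular Hopf bifurcation in \cite[Section 2.3]{Kri}.

\subsection{Overview}
Section \ref{sec:red} derives the bifurcation equation and states the estimates on its coefficients (Proposition \ref{key}). These estimates are proved in Section \ref{sec:gap}, using a result on Hill's problem that is proved in Appendix \ref{app}. Section \ref{sec:proof} contains the proofs of the theorem and its corollaries, and Section \ref{sec:disc} discusses what remains open.

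We always take $\eps$ small enough. The letters $c,C$ denote positive constants that are independent of $\eps$ and of the orbit. We write $\av f$ for the mean of $f$ over $[0,2\pi]$.

\section{Reduction to a bifurcation equation}\label{sec:red}
\subsection{A preliminary normal form}
From now on, $\lambda,\Lambda,z,w$ are independent complex variables, and $\bar q$ denotes the holomorphic extension of the conjugate of $q$. For bounded $\lambda$, \eqref{q} gives $(q-1)(\bar q-1)=s^2(1+\OO(|(\Lambda,z,w)|/|s|))$. Hence $H_1$ is holomorphic and $\OO(1/|s|)$ for $|(\Lambda,z,w)|\le c|s|$, on the branch $|q-1|\approx s$. By Cauchy's estimate,
\begin{equation}\label{H1}
H_1=\tfrac12-U(\lambda)+V_0(\lambda)\Lambda+V_1(\lambda)z+V_2(\lambda)w+\OO\big(|(\Lambda,z,w)|^2|s|^{-3}\big),
\end{equation}
with $V_1,V_2=\OO(s^{-2})$. For $z=w=0$ we have $|q-1|^2=(L^2-1)^2+L^2s^2$, and therefore $V_0=\OO(s^{-1})$.

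We make the substitution
\begin{equation}\label{sub}
(\Lambda,z,w)\mapsto\big(\Lambda+i\mu(V_1'z-V_2'w),\ z-\mu V_2,\ w-\mu V_1\big)
\end{equation}
and keep the same names for the new variables. The substitution is symplectic, since it changes $\Lambda\,d\lambda-iw\,dz$ by a closed form. It respects the real structure $w=\bar z$ and fixes $L_4$. For $0<r\le1$ define
\[
S=\diag(r^{2/3},r^{-1/3}),\qquad \chi_1=\eps^{1/3}r^{-4/3},\qquad \chi=r^{-1/3}+\chi_1.
\]

\begin{lemma}\label{prep}
For each $K\ge1$ there are $R_0,C>0$ such that the following holds for $R_0\eps\le r\le1$. On the set
\begin{equation}\label{set}
|x_1|\le K,\quad |s(x_1)|\ge r^{2/3}/K,\quad |x_2|\le Kr^{-1/3},\quad |z|,|w|\le Km,
\end{equation}
the Hamiltonian is holomorphic and, up to a constant, $H=zw-\mu h(x)+\mu\mathcal R_1(x)+\mu\mathcal R_2(x,z,w)$ with
\[
|\mathcal R_1|\le C\eps/r,\qquad|\mathcal R_2|\le Cm^2/r^2.
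\]
For $r=1$ we have $\mathcal R_1=\eps(2x_2^3+V_0(x_1)x_2)+\OO(\eps^2)$.
\end{lemma}
\begin{proof}
On \eqref{set} we have $|\Lambda|\le Km$ and $m\le R_0^{-2/3}r^{2/3}$. The substitution shifts $z,w$ by $\OO(m(\eps/r)^{4/3})$ and $\Lambda$ by $\OO(\mu m/r^2)$, so \eqref{H1} applies for $R_0$ large. Let $\mu\mathcal R_1=2\Lambda^3+\OO(\Lambda^4)+\mu V_0\Lambda$, where $\OO(\Lambda^4)$ is the Keplerian remainder. The terms $zw+\mu(V_1z+V_2w)$ become $zw-\mu^2V_1V_2$. Finally, $\mu^2V_1V_2$, the remainder in \eqref{H1} and the effect of the shift of $\Lambda$ are all $\OO(\mu m^2/r^2)$.
\end{proof}

Let $|N|\le C/\eps$, and let a prime denote differentiation with respect to $\theta=t/N$. The equations become
\begin{equation}\label{ode}
x'=\eps NF(x)+g_x,\qquad z'=iNz+g_z,\qquad w'=-iNw+g_w.
\end{equation}
Cauchy's estimate, with a larger $K$, shows that on \eqref{set}
\begin{equation}\label{g}
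|S^{-1}g_x|\le C\eps\chi/r,\qquad |g_z|+|g_w|\le Cm\eps/r^2.
\end{equation}

\subsection{Lyapunov--Schmidt reduction}
The Birkhoff normal form converges in one degree of freedom \cite{SM}. Together with action-angle variables, it gives an analytic diffeomorphism $\Gamma(\zeta_1,\zeta_2)$ from a disc in $\{\zeta_2=\bar\zeta_1\}$ onto $\mathcal T$, with constant Jacobian determinant and the following properties. The function $h\circ\Gamma$ depends only on $\zeta_1\zeta_2$, with positive derivative, and
\[
\gamma(\theta;\zeta)=\Gamma(\mathsf R_\theta\zeta),\qquad\mathsf R_\theta=\diag(e^{i\theta},e^{-i\theta}),
\]
solves $\gamma'=\ell F(\gamma)$. Here and below, $\ell=\ell(h(\Gamma(\zeta)))$. The line $x_2=0$ corresponds to an analytic curve that is invariant under $\mathsf R_\pi$. After a twist, we may therefore assume that $\Gamma(a,a)$, $a>0$, is the turning point with $x_1<\pi/3$.

Fix $a_2$ with $h_2:=h(\Gamma(a_2,a_2))\in(h_1,1)$, and a small $\mathsf R_\theta$-invariant complex neighborhood $\mathcal V$ of the disc $\{\zeta_2=\bar\zeta_1,\ |\zeta_1|\le a_2\}$. Put $E=\partial_\zeta\gamma$ and $\zeta^\perp=(i\zeta_1,-i\zeta_2)$. Then $\det E$ is constant, and
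\begin{equation}\label{E}
\gamma'=E\zeta^\perp,\qquad E'=\ell DF(\gamma)E+F(\gamma)\otimes\nabla\ell.
\end{equation}

Let $k$ be an integer with $\frac12\ell(0)\le\eps k\le2\ell(h_2)$. We add constant multipliers $\nu=(\nu_x,\nu_z,\nu_w)\in\mathbb C^4$ to \eqref{ode}:
\begin{equation}\label{mod}
\begin{gathered}
x'=(1+\kappa)\ell F(x)+g_x-E\nu_x,\\
z'=iNz+g_z-\nu_ze^{ik\theta},\qquad w'=-iNw+g_w-\nu_we^{-ik\theta}.
\end{gathered}
\end{equation}
We treat $\kappa$ as a free parameter. The system \eqref{mod} reduces to \eqref{ode} when $\nu=0$ and
\begin{equation}\label{phys}
(1+\kappa)\ell=\eps N.
\end{equation}
We look for solutions of the form
\begin{equation}\label{ans}
x=\gamma+Ev_x,\qquad z=e^{ik\theta}(A+mv_z),\qquad w=e^{-ik\theta}(B+mv_w).
\end{equation}
The data $(\zeta,A,B,N,\kappa)$ are called real if $\zeta_2=\bar\zeta_1$, $B=\bar A$ and $N,\kappa\in\mathbb R$.

\begin{lemma}\label{LS}
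There is a $c_0>0$ such that the following holds for $\zeta\in\mathcal V$, $|A|,|B|\le m$, $|N-k|\le\frac34$ and $|\kappa|\le c_0$. The system \eqref{mod} has a unique solution $(v,\nu)$ such that $v$ is $2\pi$-periodic, $\av v=0$ and $\sup|v|\le c_0$. It is holomorphic in the data, it is real for real data, and
\begin{equation}\label{LSest}
v=\OO(\eps),\qquad \nu_z=i(N-k)A+\OO(\eps m).
\end{equation}
If $(\tilde v,\tilde\nu)$ is any solution on $[0,2\pi]$ with $\sup|\tilde v|\le c_0$, and $J=\tilde v(2\pi)-\tilde v(0)$, then
\begin{equation}\label{comp}
\Big|\nu_w-\tilde\nu_w-\frac{m}{2\pi}J_w\Big|\le Cm(\eps+|N-k|)(|J|+|\av{\tilde v}|).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{E}, the system reads $v'=Mv+\phi(v,\theta)-\hat\nu$, where
\begin{align*}
M&=\diag\big(-\zeta^\perp\otimes\nabla\log\ell,\ i(N-k),\ -i(N-k)\big),\\
\hat\nu&=\big(\nu_x-\kappa\zeta^\perp,\ (\nu_z-i(N-k)A)/m,\ (\nu_w+i(N-k)B)/m\big),\\
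\phi_x&=E^{-1}\big[(1+\kappa)\ell(F(\gamma+Ev_x)-F(\gamma))-\ell DF(\gamma)Ev_x+g_x\big],
\end{align*}
$\phi_z=e^{-ik\theta}g_z/m$ and $\phi_w=e^{ik\theta}g_w/m$. By \eqref{g} with $r=1$, we have $\phi(0,\theta)=\OO(\eps)$. The Lipschitz constant of $\phi$ is $\OO(c_0+\eps)$, and that of $\phi_w$ is $\OO(\eps)$.

The first block of $M$ is nilpotent. Hence $M$ lies in a compact set of matrices with no eigenvalue in $i\mathbb Z\setminus\{0\}$. The linear problem $v'=Mv+f-\hat\nu$, with prescribed $J=v(2\pi)-v(0)$ and $\av v$, therefore has a unique solution $(v,\hat\nu)$, bounded by $C(\sup|f|+|J|+|\av v|)$. The contraction principle gives the first part of the lemma. The same bound gives $\sup|\tilde v-v|\le C(|J|+|\av{\tilde v}|)$. Subtracting the means of the two $w$-equations then gives \eqref{comp}.
\end{proof}

By uniqueness, the shift $\theta\mapsto\theta+\varphi$ acts on the data and the multipliers by
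\begin{equation}\label{equi}
(\zeta,A,B)\mapsto(\mathsf R_\varphi\zeta,e^{ik\varphi}A,e^{-ik\varphi}B),\qquad
\nu\mapsto(\mathsf R_\varphi\nu_x,e^{ik\varphi}\nu_z,e^{-ik\varphi}\nu_w).
\end{equation}
When \eqref{phys} holds, we evaluate the action on the solution of Lemma \ref{LS} and expand it:
\[
\mathcal A=\av{NH-\Lambda\lambda'+iwz'}=\sum_{n,n'\ge0}c_{nn'}(\zeta,N)A^nB^{n'}.
\]

\begin{lemma}\label{struct}
We have
\begin{equation}\label{slow}
\nu_x=\kappa\zeta^\perp+\OO\big(|\zeta|(\eps^{4/3}+\eps|\kappa|)\big).
\end{equation}
If \eqref{phys} holds, then $\nu_z=i\partial_B\mathcal A$, $\nu_w=-i\partial_A\mathcal A$ and
\begin{equation}\label{cequi}
c_{nn'}(\zeta,N)=e^{ik(n-n')\varphi}c_{nn'}(\mathsf R_\varphi\zeta,N).
\end{equation}
For real data, $c_{n'n}=\overline{c_{nn'}}$.
\end{lemma}
\begin{proof}
We have $\hat\nu_x=\av{\phi_x}=\av{E^{-1}g_x}+\OO(\eps|\kappa|+\eps^2)$. Up to $\OO(\eps^{4/3})$, $g_x$ is a constant multiple of the Hamiltonian vector field of $2x_2^3+V_0x_2$ at $\gamma$. Since $\det E$ is constant, its contribution is a multiple of the Hamiltonian vector field, in $\zeta$, of the mean of this function along $\gamma$. That mean vanishes, because the function is odd in $x_2$. Moreover, $\nu_x=0$ at $\zeta=0$, by \eqref{equi} with $\varphi=2\pi/k$. The Schwarz lemma now gives \eqref{slow}.

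Next, vary $A$ and $B$. By \eqref{mod}, the variation of $\mathcal A$ is $i\nu_w\av{e^{-ik\theta}\delta z}-i\nu_z\av{e^{ik\theta}\delta w}$, plus a constant multiple of $\nu_x\wedge\av{\delta v_x}$. Since $\av v=0$, this equals $i\nu_w\delta A-i\nu_z\delta B$. The remaining claims hold because $\mathcal A$ is invariant under shifts and real on real loops.
\end{proof}

\begin{lemma}\label{param}
Let $\eta$ be small enough. Each element of $\mathcal P$ has real data $\zeta\ne0$ and $\kappa=\OO(\eps^{4/3})$, which satisfy \eqref{phys} and depend continuously on the element, with the following property. For every integer $k$ with $|N-k|\le\frac34$, the element is the solution of Lemma \ref{LS} with $\nu=0$ and $A=\av{ze^{-ik\theta}}$. Moreover, $|A|\le\eta m$.
\end{lemma}
\begin{proof}
By \eqref{P} and \eqref{ode}, $x$ is $\OO(\eta+\eps)$-close to $\gamma(\cdot;\zeta^0)$, where $\Gamma(\zeta^0)=x(0)$. The map $\zeta\mapsto\av{E^{-1}(x-\gamma)}$ has derivative $-I+\OO(\sup|x-\gamma|)$. It therefore has a unique zero $\zeta$ near $\zeta^0$, and this zero is continuous in $x$. Define $\kappa$ by \eqref{phys} and $v$ by \eqref{ans}. Since $|z|\le\eta m$, both are $\OO(\eta+\eps)$, and the uniqueness in Lemma \ref{LS} applies. If $\zeta=0$, then the shift by $2\pi/k$ fixes the data, and hence the solution. This contradicts the minimality of the period. Thus $\zeta\ne0$, and \eqref{slow} gives $\kappa=\OO(\eps^{4/3})$.
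\end{proof}

After a time shift, we have $\zeta=(a,a)$ with $0<a\le a_2$. Let $h=h(\Gamma(a,a))$ and $\Pi(s)=s^3-(3+2h)s+2$. Evaluating $\Pi$ at $-2,0,1,2$ shows that its roots satisfy $s_1<-2<0<s_2<1<s_3<2$. Define
\begin{equation}\label{ystar}
y_*(a)=\frac1\ell\int_0^{s_2}\frac{2\sqrt s\,ds}{\sqrt{3(4-s^2)\Pi(s)}}.
\end{equation}

\begin{proposition}\label{key}
Let $\zeta=(a,a)$ with $0<a\le a_2$. Let $N$ and $\kappa$ be real and satisfy \eqref{phys}, $|N-k|\le\eps^{5/6}$ and $|\kappa|\le\eps$. Then, uniformly in $a$,
\[
|c_{10}|\ge cm\,e^{-ky_*(a)},\qquad |c_{nn'}|\le Cm^{2-n-n'}e^{-ky_*(a)}\quad\text{for all }n\ne n'.
\]
\end{proposition}

\section{Existence of the gaps}\label{sec:gap}
In this section, we prove Proposition \ref{key}. We first construct a non-periodic family of solutions of \eqref{mod} that extends to a distance $\OO(\eps)$ from the singularities of $\gamma$. Its multipliers contain no resonant terms, so by \eqref{comp} these terms are determined by its jump over one period. We then estimate this jump.

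\subsection{Analysis of the slow flow in complex time}
Let $\mathcal H(b)$ be the closed hexagon with vertices $\pm ib$, $2\pi\pm ib$ and $\pi\pm i(b+\beta)$, where $\beta>0$ is fixed in the next lemma. We call the first four vertices corners and the last two apexes.

\begin{lemma}\label{sing}
There is a $\beta>0$ such that, for $0<a\le a_2$, $\gamma=\gamma(\cdot;a,a)$ extends holomorphically to $\mathcal H(y_*)$ without its corners. Let $r(\theta)$ be the minimum of $1$ and the distance to the corners. Then, uniformly in $a$,
\[
|\gamma_1|\le C,\qquad cr^{2/3}\le|s(\gamma_1)|\le Cr^{2/3},\qquad|\gamma_2|\le Cr^{-1/3},
\]
and $\gamma_1(iy_*-it)=\alpha(\ell t)^{2/3}(1+o(1))$ as $t\to0$, where $\alpha=(27/2)^{1/3}$. Moreover, $y_*\ge c$ and $y_*=\log(1/a)+\OO(1)$.
\end{lemma}
\begin{proof}
By conservation of $h$, the function $s=s(\gamma_1)$ satisfies $(s')^2=\frac34\ell^2(s^2-4)\Pi(s)/s$. Hence $\theta(s)$ is a Schwarz--Christoffel map of the upper half-plane. It has right angles at $s_1,-2,s_2,s_3,2$ and the angle $3\pi/2$ at $0$, and it is regular at $\infty$. Its image is an L-shaped polygon, with vertices
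\[
\theta(0)=iy_*,\quad\theta(s_2)=0,\quad\theta(s_3)=\pi,\quad\theta(2)=\pi+iy_2,\quad\theta(s_1)=-d+iy_2,\quad\theta(-2)=-d+iy_*
\]
for some $d>0$. The length $y_2-y_*$ is the integral over $[s_1,-2]$ of $((s-s_1)(-2-s))^{-1/2}$ times a function bounded below. Hence $y_2-y_*\ge2\beta$ for some $\beta>0$ independent of $a$.

The polygon contains the rectangle $[0,\pi]\times[0,y_*+\beta]$, on which $s\ne\pm2$. We have $\im\theta(\infty)=y_2$ and $\theta(s)-\theta(\infty)=\OO(1/s)$ uniformly, so $s$ is uniformly bounded on the rectangle. Near $s=0$ we have, again uniformly, $\theta(s)=iy_*-i\ell^{-1}(s/\alpha)^{3/2}(1+\OO(s))$. Since $\theta(s)$ is injective, $s$ is small only near $iy_*$. This proves the claims for $\gamma_1=2\arcsin(s/2)$ on the rectangle, and conservation of $h$ gives the bound on $\gamma_2$. We extend $\gamma$ by reflection in the lines $\re\theta=\pi$ and $\im\theta=0$.

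Finally, the integrand in \eqref{ystar}, including the factor $1/\ell$, equals $((s_2-s)(s_3-s))^{-1/2}(1+\OO(|s-1|+h))$. Since $ca\le s_3-s_2\le Ca$, this gives $y_*=\log(1/a)+\OO(1)$. Positivity and continuity then give $y_*\ge c$.
\end{proof}

The height $y_*$ is unbounded as $a\to0$, so we move the base line. Choose $a_0$ so small that $\mathcal V$ contains the polydisc of radius $2a_0$, and that $y_*\ge\log(a_0/a)+1$ for $a\le a_0$. Put
\[
y_0=\max\{0,\log(a_0/a)\},\qquad b_*=y_*-y_0\in[c,C],\qquad\delta=e^{-kb_*}.
\]
For the rest of this section, we take $\zeta=(ae^{-y_0},ae^{y_0})\in\mathcal V$. This replaces $\gamma(\theta)$ by $\gamma(\theta+iy_0)$, and we translate $r$ in the same way. The identity \eqref{cequi} extends analytically to $\varphi=iy_0$. In view of $c_{n'n}=\overline{c_{nn'}}$ at $(a,a)$, it therefore suffices to prove, at the new $\zeta$, that
\begin{equation}\label{goal}
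|c_{10}|\ge cm\delta,\qquad|c_{nn'}|\le Cm^{2-n-n'}\delta\quad\text{for }n>n'.
\end{equation}

We work on $\mathcal D=\mathcal H(b)$, where $b=b_*-R/N$ and $R$ is a large constant. The set $\mathcal D$ is uniformly bounded and contained in $\mathcal H(y_*)-iy_0$, and $r\ge cR\eps$ on $\mathcal D$. Until $R$ is fixed, all constants are independent of $R$.

On the convex set $\mathcal H(y_*)-iy_0$, the distance to each corner is comparable to an affine function. Consequently, if $\vartheta$ lies on a segment from $\theta\in\mathcal D$ to a real point or an apex of $\mathcal D$, then
\begin{equation}\label{geo}
r(\vartheta)\ge c\,(r(\theta)+|\theta-\vartheta|).
\end{equation}
Let $\Psi(\theta,\vartheta)$ be the transition matrix of $\xi'=\ell DF(\gamma)\xi$, and let $S$ be evaluated at $r=r(\theta)$.

\begin{lemma}\label{trans}
For the pairs $\theta,\vartheta$ in \eqref{geo}, taken in either order,
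\begin{equation}\label{Psi}
\|S(\theta)^{-1}\Psi(\theta,\vartheta)S(\vartheta)\|\le C\max\Big\{\frac{r(\vartheta)}{r(\theta)},\Big(\frac{r(\theta)}{r(\vartheta)}\Big)^{2/3}\Big\}.
\end{equation}
Moreover, $\|S^{-1}E\|\le C/r$ and $\|E^{-1}S\|\le Cr^{-2/3}$ on $\mathcal D$.
\end{lemma}
\begin{proof}
Near a singularity $\theta_*$, $|\gamma_1'|$ is comparable to $r^{-1/3}$. A fundamental system is given by $\gamma'$ and the solution $\psi$ with first component $\gamma_1'\int_{\theta_*}^\theta(\gamma_1')^{-2}$. Its Wronskian is $-1/(3\ell)$, and $|S^{-1}\gamma'|\le C/r$, $|S^{-1}\psi|\le Cr^{2/3}$. Since $\det S=r^{1/3}$, \eqref{Psi} follows for two points near $\theta_*$. Away from the singularities, $\Psi$ is bounded. By \eqref{geo}, the two points are never near different singularities, so \eqref{Psi} holds in general. The first bound on $E$ follows from \eqref{E} by variation of constants along vertical segments. The second follows from the first, because $\det E$ is constant.
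\end{proof}

\subsection{Existence of an analytic family of solutions}
We look for solutions of \eqref{mod} of the form
\begin{equation}\label{fam}
(x,z,w)=(\gamma(\theta),Z,W)+\xi(\theta,Z,W),\qquad Z=Ae^{ik\theta},\quad W=Be^{-ik\theta}.
\end{equation}
Here $\xi=(\xi_x,\xi_z,\xi_w)$ is continuous on $\mathcal D\times\{|Z|,|W|\le m\}$ and holomorphic in the interior. We split such functions into harmonics $\xi_j$, defined by
\[
\diag(1,1,e^{-i\varphi},e^{i\varphi})\,\xi(\theta,Ze^{i\varphi},We^{-i\varphi})=\sum_{j\in\mathbb Z}e^{ij\varphi}\xi_j(\theta,Z,W).
\]
We put
\[
|\xi|_\theta=\sup_{Z,W}\max\{|S^{-1}\xi_x|,\ |\xi_z|/m,\ |\xi_w|/m\},
\]
and use the same notation for single components. By Parseval's identity and the Cauchy--Schwarz inequality, for $\im\vartheta=y>0$ we have
\begin{equation}\label{CS}
\Big|\sum_{j\ge1}e^{ijk\vartheta}\xi_{\pm j}\Big|_\theta\le C\mathcal K(y)|\xi|_\theta,\qquad\mathcal K(y)=e^{-ky}\big(1+(ky)^{-1/2}\big).
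\end{equation}
The same holds for any other weights on the components.

The function \eqref{fam} solves \eqref{mod} on $[0,2\pi]$, for all $|A|,|B|\le m$, provided that
\begin{equation}\label{harm}
\partial_\theta\xi_j+ijk\xi_j-\diag(\ell DF(\gamma),0,0)\xi_j=f(\xi)_j-\delta_{j0}\hat E\hat\nu .
\end{equation}
Here $\hat E=\diag(E,m,m)$, the unknown $\hat\nu(Z,W)$ has only the harmonic $0$, and
\begin{gather*}
f_x=(1+\kappa)\ell F(\gamma+\xi_x)-\ell F(\gamma)-\ell DF(\gamma)\xi_x+g_x,\\
f_z=i(N-k)\xi_z+g_z,\qquad f_w=-i(N-k)\xi_w+g_w.
\end{gather*}
The multipliers $\tilde\nu$ of this solution are related to $\hat\nu(A,B)$ as in the proof of Lemma \ref{LS}. In particular,
\begin{equation}\label{nut}
\tilde\nu_w\text{ is $B$ times a function of }AB.
\end{equation}

\begin{lemma}\label{exist}
For $R$ large enough, \eqref{harm} has a solution with $|\xi|_\theta\le C\eps/r$ on $\mathcal D$, $\xi_0(2\pi)=\xi_0(0)$ and $\av{\hat E^{-1}\xi_0}=0$.
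\end{lemma}
\begin{proof}
We first solve \eqref{harm} for a given $f$ with
\begin{equation}\label{fnorm}
|f_x|_\theta\le\eps\chi/r,\qquad|f_z|_\theta,\ |f_w|_\theta\le\eps/r^2.
\end{equation}
For $j=0$, the problem for $\hat E^{-1}\xi_0$ on $[0,2\pi]$ is the linear problem in the proof of Lemma \ref{LS}, with the fast block of $M$ equal to zero. Hence $|\xi_0|_\theta+|\hat\nu|\le C\eps$ for real $\theta$. We continue $\xi_0$ to $\mathcal D$ by the linear equation, and estimate it along vertical segments. By \eqref{geo} and Lemma \ref{trans}, the slow part is bounded by $C(\eps/r)(1+\int\chi\,|d\vartheta|)$, and the fast part by $C\eps(1+\int r(\vartheta)^{-2}|d\vartheta|)$. Both are at most $C\eps/r$.

For $j>0$, we integrate along the segment from the upper apex $\theta_+$:
\[
\xi_j(\theta)=\int_{\theta_+}^\theta e^{ijk(\vartheta-\theta)}\diag(\Psi(\theta,\vartheta),1,1)f_j(\vartheta)\,d\vartheta.
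\]
On this segment, $\im(\vartheta-\theta)\ge c|\vartheta-\theta|$. Since $\chi\le2/r$, \eqref{geo}, \eqref{Psi} and \eqref{CS} bound the sum over $j>0$ by
\[
C\frac\eps{r^2}\int_0^\infty\mathcal K(ct)\,dt\le C\frac{\eps^2}{r^2}.
\]
For $j<0$ we use the lower apex. This defines a linear solution operator, and \eqref{fnorm} implies $\|\xi\|:=\sup_{\mathcal D}(r/\eps)|\xi|_\theta\le C$.

Now let $|\xi|_\theta\le c$. By Lemma \ref{sing}, \eqref{g} and $|\kappa|\le\eps$,
\begin{equation}\label{fest}
|f_x|_\theta\le\frac Cr\big(\eps\chi+|\xi|_\theta^2\big),\qquad|f_z|_\theta,\ |f_w|_\theta\le C\frac\eps{r^2}+\eps^{5/6}|\xi|_\theta.
\end{equation}
If $\|\xi\|\le C_1$, then $|\xi|_\theta\le CC_1/R$ and $|\xi|_\theta^2\le CC_1^2R^{-2/3}\eps\chi$. Take $R$ large and $\eps$ small, depending on $C_1$. The composition of $f$ with the solution operator then maps the ball of radius $C_1$ holomorphically into a ball whose radius $C_0$ is independent of $C_1$. With $C_1=4C_0$, Cauchy's estimate shows that it is a contraction on the ball of radius $C_0$.
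\end{proof}

\subsection{The upper bound}
The functions $\gamma$, $E$ and $r$ agree on the two vertical sides of $\mathcal D$. We define the jump and its norm by
\begin{gather*}
\Delta(y,Z,W)=\xi(2\pi+iy,Z,W)-\xi(iy,Z,W),\qquad|y|\le b,\\
[\Delta]_y=\max\{(\eps/r)^{2/3}|\Delta_x|_{iy},\ |\Delta_z|_{iy},\ |\Delta_w|_{iy}\}.
\end{gather*}
The additional weight allows for the growth of the solution $\psi$ away from the singularity. Let $\rho(y)=e^{k(|y|-b)}$.

\begin{lemma}\label{jump}
For $R$ large enough, $[\Delta]_y\le C\rho(y)$.
\end{lemma}
\begin{proof}
The jump solves \eqref{harm} on the imaginary axis, without the multiplier and with $f$ replaced by the difference $f^\Delta$ of its values on the two sides. By Cauchy's estimate and Lemma \ref{exist}, all terms of $f$ other than those with the factor $N-k$ have Lipschitz constant $C\eps/r^2$ in the norm $|\cdot|_\theta$. Therefore
\begin{equation}\label{lip}
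[f^\Delta]_y\le\big(C\eps r^{-2}(r/\eps)^{2/3}+\eps^{5/6}\big)[\Delta]_y\le C\chi_1[\Delta]_y,\qquad\int_{-b}^b\chi_1\,dy\le CR^{-1/3}.
\end{equation}
The first estimate also holds for each fixed $(Z,W)$.

Consider the path from $i\tilde y$ to $iy$, and let $t$ be the length of the part on which the distance to the real axis increases. Split the path at $0$ if necessary. By \eqref{geo}, \eqref{Psi} and $r\ge c\eps$, the transition matrix along the path is bounded by $C(1+kt)^2$ in the norms $[\cdot]$.

We integrate the positive harmonics from $b$ and the negative ones from $-b$. For these we use \eqref{CS} and the identity $e^{-k|y-\tilde y|}=e^{-2kt}\rho(y)/\rho(\tilde y)$. We integrate the harmonic $0$ from $y=0$, where it vanishes, and use $1=e^{-kt}\rho(y)/\rho(\tilde y)$. Lemma \ref{exist} gives $[\Delta]_y\le C$. This bounds the data at $\pm b$, and it proves the lemma for $b-|y|\le1/k$. For the remaining $y$ we obtain
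\[
\frac{[\Delta]_y}{\rho(y)}\le C+C\int_{-b}^b\big(1+(k|y-\tilde y|)^{-1/2}\big)\chi_1(i\tilde y)\frac{[\Delta]_{\tilde y}}{\rho(\tilde y)}\,d\tilde y.
\]
By \eqref{lip} and $\chi_1/k\le CR^{-4/3}$, the integral operator has norm $\OO(R^{-1/3})$ on bounded functions. The claim follows.
\end{proof}

We now fix $R$ and allow the constants to depend on it, so that $e^{-kb}$ is comparable to $\delta$. Written in the form \eqref{ans}, the solution \eqref{fam} has
\[
\tilde v(\theta)=\sum_je^{ijk\theta}\hat E^{-1}\xi_j(\theta,A,B)=\OO(\eps),\qquad J=\hat E^{-1}\Delta(0,A,B).
\]
Lemmas \ref{trans}, \ref{exist} and \ref{jump} give
\[
|\hat E^{-1}\xi|\le C\eps^{-2/3}\ \text{ on }\mathcal D,\qquad|\hat E^{-1}\Delta|\le C\eps^{-2/3}\rho(y).
\]
In particular, $|J|\le C\eps^{-2/3}\delta$. The harmonic $0$ does not contribute to $\av{\tilde v}$. For $j>0$, we deform $[0,2\pi]$ to the upper part of $\partial\mathcal D$. The two vertical sides combine to an integral of the jump, and $\im\theta\ge b$ on the other two sides. For $j<0$ we use the lower part. By \eqref{CS},
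\[
|\av{\tilde v}|\le C\eps^{-2/3}\Big(\int_0^b\mathcal K(y)\rho(y)\,dy+\mathcal K(b)\Big)\le C\eps^{-2/3}\delta.
\]
Now \eqref{comp} and Lemma \ref{struct} give
\begin{equation}\label{transfer}
-i\partial_A\mathcal A=\tilde\nu_w+\frac1{2\pi}\Delta_w(0,A,B)+\OO(\eps^{1/6}m\delta),\qquad|A|,|B|\le m.
\end{equation}
We have $|\Delta_w(0,A,B)|\le Cm\delta$. By \eqref{nut}, $\tilde\nu_w$ contributes only to the coefficients with $n=n'$. Cauchy's estimate therefore proves the upper bound in \eqref{goal}.

\subsection{The lower bound}
Near the singularity $ib_*$ we introduce the variables
\begin{equation}\label{inner}
\sigma=iN(\theta-ib_*),\qquad q=1+im(Y-X),\qquad\bar q=1-im(Y+X).
\end{equation}
As $\mu\to0$, the equations of motion of \eqref{H} converge to Hill's equations in imaginary time,
\begin{equation}\label{Hill}
X''=2Y'-3X+\frac X{\varrho^3},\qquad Y''=2X'+\frac Y{\varrho^3},\qquad\varrho=Y\Big(1-\frac{X^2}{Y^2}\Big)^{1/2}.
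\end{equation}
Here the prime denotes $d/d\sigma$.

\begin{proposition}\label{hill}
Let $\beta_0,R_1>0$. The system \eqref{Hill} has no holomorphic solution on the sector $|\arg\sigma|<\frac\pi2+\beta_0$, $|\sigma|>R_1$, such that
\begin{equation}\label{asym}
X=\OO(\sigma^{-1/3}),\qquad Y=\alpha\sigma^{2/3}+\OO(\sigma^{-1/3}).
\end{equation}
\end{proposition}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

Suppose that the lower bound in \eqref{goal} fails. Then there is a sequence of parameters with $\eps\to0$ and $c_{10}=o(m\delta)$. We set $Z=W=0$, also in the norm $[\cdot]$. The components $\Delta_x$, $\Delta_z$, $\Delta_w$ then have the harmonics $0$, $-1$, $1$, respectively. At $y=0$ we have $\Delta_x=0$ and $\Delta_z=\OO(m\delta)$, and \eqref{transfer} gives $\Delta_w=o(m\delta)$.

We integrate all components upwards from $y=0$. The homogeneous solutions for $\Delta_z$ and $\Delta_w$ are $e^{-ky}$ and $e^{ky}$. With $\Phi(y)=[\Delta]_y/\rho(y)$, the estimates in the proof of Lemma \ref{jump} give
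\[
\Phi(y)\le o(1)+Ce^{-2ky}+C\int_0^y\chi_1\Phi\,d\tilde y.
\]
We have $\int_0^b\chi_1\,dy\le C$ and $\int_0^b\chi_1e^{-2ky}dy\to0$. Gronwall's inequality gives $\Phi(y)\le o(1)+Ce^{-2ky}$, and hence
\begin{equation}\label{nojump}
\sup_{0\le y\le b}[\Delta]_y\to0.
\end{equation}

Consider the solution $(\gamma,0,0)+\xi(\cdot,0,0)$ of \eqref{mod} near $ib_*$, and its translate by $2\pi$. In terms of $\sigma$, their domains exhaust the upper and the lower half, respectively, of
\[
\Sigma=\{\re\sigma\ge R-(\beta/\pi)|\im\sigma|\}.
\]
On compact subsets of $\Sigma$, Lemmas \ref{sing} and \ref{exist} give
\[
\lambda/m=\alpha\sigma^{2/3}+\OO(\sigma^{-1/3})+o(1),\qquad\Lambda/m=\OO(\sigma^{-1/3}),\qquad z/m,\ w/m=\OO(\sigma^{-1}),
\]
where the constants in the $\OO$-terms do not depend on the compact set. The same estimates hold before the substitution \eqref{sub}. The multipliers $\tilde\nu_z$ and $\tilde\nu_w$ vanish. Since $\tilde\nu_x=\OO(\eps)$ and $\|S^{-1}E\|\le C/r$, the term $E\tilde\nu_x$ contributes $\OO(\eps)$ to the $\sigma$-derivatives of $\lambda/m$ and $\Lambda/m$.

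By the Arzel\`a--Ascoli theorem, a subsequence of the scaled solutions converges locally uniformly on each closed half of $\Sigma$. By \eqref{q} and \eqref{inner}, the limits give solutions of \eqref{Hill} that satisfy \eqref{asym}. By \eqref{nojump}, they agree on the half-line $\sigma\ge R$. They therefore form one holomorphic solution on $\Sigma$, which contradicts Proposition \ref{hill}. This proves \eqref{goal}, and hence Proposition \ref{key}. \qed

\section{Completing the proof of Theorem \ref{main}}\label{sec:proof}
\subsection{No family crosses a resonance}
Fix an integer $k$ and consider an element of $\mathcal P$ with $|N-k|\le\eps^{5/6}$. Define
\[
\Omega=\sum_{n\ge1}nc_{nn}|A|^{2n-2}.
\]
By Lemmas \ref{struct} and \ref{param}, $\Omega$ is real, invariant under time shifts and continuous. The terms of $\partial_B\mathcal A$ with $n=n'$ are obtained by averaging over rotations of $(A,B)$. Hence \eqref{LSest} and the Schwarz lemma give
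\begin{equation}\label{Omega}
\Omega=N-k+\OO(\eps).
\end{equation}
Shift time so that $\zeta=(a,a)$. Proposition \ref{key} applies, since $\kappa=\OO(\eps^{4/3})$. The equation $\partial_B\mathcal A=0$ and the bound $|A|\le\eta m$ give
\[
|\Omega A+c_{01}|\le C\eta m\,e^{-ky_*}\le\tfrac12|c_{01}|,
\]
provided that $\eta$ is small enough. As $c_{01}\ne0$, we conclude that $\Omega\ne0$.

Now assign to each element of $\mathcal P$ the sign of $\Omega$ if $|N-k|\le\eps^{5/6}$, and the sign of $N-k$ otherwise. By \eqref{Omega}, this function is locally constant, and it equals the sign of $N-k$ whenever $|N-k|>C\eps$. On a connected subset of $\mathcal P$, we therefore have either $N\ge k-C\eps$ throughout or $N\le k+C\eps$ throughout. Taking the largest $k$ for which the first alternative holds gives the bounds on $N$ in (i). Finally, $\ell(h(x))=\eps N+\OO(\eps)$ along each orbit, by Lemmas \ref{LS} and \ref{param}. The bound on $h$ thus follows from Lemma \ref{twist}.

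\subsection{Existence of the sets $\mathcal B_k$}
Take real data with $\zeta=(a,a)$, $a>0$, and define $N$ by \eqref{phys}. Then $\nu_x=(\nu_1,\bar\nu_1)$ and $\nu_w=\bar\nu_z$. We claim that the equations
\begin{equation}\label{three}
\im\nu_1=0,\qquad\nu_z=0
\end{equation}
imply $\nu=0$. Indeed, if $\nu_z=0$, then $H'$ is a nonzero constant times $x'\wedge E\nu_x$. Taking the mean gives
\[
(\zeta^\perp+\av{E^{-1}E'v_x})\wedge\nu_x=0.
\]
The mean in this formula is $\OO(\eps)$, and it vanishes at $\zeta=0$ by equivariance. Hence it is $\OO(\eps a)$. For real $\nu_1$ we obtain $(2i+\OO(\eps))a\nu_1=0$, which proves the claim.

We solve \eqref{three} for $(\kappa,A)$ in the cylinder $|\kappa|\le c\eps$, $|A|\le\frac12\eta m$. The parameter $a$ runs through the interval $[a_-,a_+]$ defined by $|\ell/\eps-k|\le\frac12$. By \eqref{slow}, every solution has $\kappa=\OO(\eps^{4/3})$. In the stated range of $k$, the corresponding orbit satisfies \eqref{P}. Its period is minimal, because a shift that fixes the orbit also fixes the datum $\zeta\ne0$ constructed in Lemma \ref{param}. The orbit therefore belongs to $\mathcal P$.

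By \eqref{LSest}, \eqref{slow} and Cauchy's estimate, the map
\[
(\kappa/\eps,\ A/m)\mapsto(\im\nu_1/(a\eps),\ \nu_z/m)
\]
is $C^1$-close to $(\kappa/\eps,\ i(N-k)A/m)$. At $a=a_\pm$ it therefore has exactly one zero. This zero is nondegenerate, with $N=k\pm\frac12+\OO(\eps^{1/3})$ and $A=\OO(\eps m)$, so that $\ecc=\OO(\mu^{5/6})$.

By the Leray--Schauder continuation principle \cite{LSch}, the component of the solution set through either of these two zeros contains the other one or meets the boundary of the cylinder. Part (i) excludes the first possibility. Each component thus contains a point with $|A|=\frac12\eta m$. At this point, \eqref{LSest} gives $N=k+\OO(\eps)$ and $\ecc\ge\frac12\eta m$. By Lemma \ref{param} and uniqueness, the zero at $a_+$ for $k$ and the zero at $a_-$ for $k+1$ give the same orbit. We let $\mathcal B_k$ be the union of the images in $\mathcal P$ of their components. This proves (ii). \qed

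\subsection{Proof of Corollary \ref{brown}}
Take $h_1=\frac12$. For small $\tau$ we have $u_\tau\in\mathcal P$. Let $(0,\tau_1]$ be the maximal initial interval on which this holds. By Theorem \ref{main}(i), $h\le C\eps$ and $|N-1/\omega_2|\le1+2C\eps$ on this interval. By \eqref{q}, these orbits satisfy $|q-e^{i\pi/3}|\le C(\sqrt\eps+m)\le C\mu^{1/4}$.

If some member leaves this disc, then $\tau_1<1$, and $u_{\tau_1}$ attains equality in one of the inequalities in \eqref{P}. Since $h$ and $\eps N-\ell(h)$ are $\OO(\eps)$, it is the one for $\ecc$. Let $k$ be an integer nearest to $N$. Then $z=Ae^{ik\theta}+\OO(\eps m)$ with $|A|\ge\frac12\eta m\gg\eps$. Differentiating \eqref{q} gives
\[
\dot q=\tfrac i{\sqrt2}\big(3\bar z+e^{2i\lambda}z\big)+\OO(\eps).
\]
The term $3\bar z$ dominates, so $\dot q$ never vanishes and has winding number $-k$. A simple regular closed curve has turning number $\pm1$. \qed

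\subsection{Proof of Corollary \ref{nf}}
Let $\mu=\mu_k$ and $N=1/\omega_2=k+\OO(\eps)$. Put $A=B=0$ and define $\kappa$ by \eqref{phys}. Proposition \ref{key} applies for all small $a$. By \eqref{cequi}, $c_{10}$ is $\zeta_2^k$ times a holomorphic function of $\zeta_1\zeta_2$. This function is nonzero at $0$, because $y_*=\log(1/a)+\OO(1)$.

Now put $\zeta_1=0$. Let $\mathcal F$ be the vector field \eqref{ode} in the variables $(x,z/m,w/m)$. Its eigenvalues at $L_4$ are $\pm i$ and $\pm ik$, and its left and right eigenvectors are $\OO(\eps)$-close to those for $g=0$. By \eqref{equi}, the solution of Lemma \ref{LS} has the form $\mathcal U(\zeta_2e^{-i\theta})$, where $\mathcal U$ is holomorphic, $\mathcal U(0)=L_4$ and
\[
-it\,\mathcal U'(t)=\mathcal F(\mathcal U(t))-d_1t\,(\partial_2\Gamma(0,t),0,0)-d_2t^k(0,0,0,1),\qquad d_2\ne0.
\]
Applying the left eigenvector for $-i$ to the terms of order $t$ gives $d_1=0$.

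Let $\mathsf w$ be the normal form coordinate that belongs to $-ik$, and put $f=\mathsf w\circ\mathcal U$. The two resonant coefficients of degree $k+1$ are complex conjugate. If they vanished, we would have
\[
-itf'=-ikf\,(1+\OO(t^2))-d_3t^k+\OO(t^{k+1}),\qquad d_3\ne0.
\]
The terms of order less than $k$ give $f=\OO(t^k)$. The terms of order $k$ then give $d_3=0$, a contradiction. \qed

\section{Discussion}\label{sec:disc}
Theorem \ref{main} confirms, for small $\mu$, that the tadpoles lie on separate families, as Deprit and Henrard observed. It follows these families up to eccentricities of order $\mu^{1/3}$, where their orbits are no longer simple curves. We do not prove that they end on multiply covered short-period orbits, and we do not exclude connections between them at larger eccentricities. To continue beyond $\eta\mu^{1/3}$, one would need a version of Proposition \ref{hill} for solutions of Hill's problem that carry a free epicycle.

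The lower bound in Proposition \ref{key} comes from a compactness argument. It gives no explicit range of $\mu$, and so we make no claim about the Sun--Jupiter value. We have also not treated horseshoe orbits. These approach the small primary from both sides, so two collision singularities contribute to the resonant term, and their contributions may cancel.

\appendix
\section{Proof of Proposition \ref{hill}}\label{app}
Suppose that such a solution exists. We show that it is given by a convergent series, and then that the coefficients of this series grow factorially. We differentiate $\OO$-estimates freely, which is justified by Cauchy's estimate on slightly smaller sectors.

\subsection*{Normalization}
The first equation in \eqref{Hill} gives $3X=2Y'+\OO(\sigma^{-7/3})$. The second then gives $Y''=-3Y^{-2}+\OO(\sigma^{-10/3})$. Since $6/\alpha^3=4/9$, the function $u=Y-\alpha\sigma^{2/3}$ satisfies
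\[
u''-\tfrac49\sigma^{-2}u=\OO(\sigma^{-10/3}).
\]
The homogeneous solutions are $\sigma^{4/3}$ and $\sigma^{-1/3}$. Hence $u=d\sigma^{-1/3}+\OO(\sigma^{-4/3})$ for some $d\in\mathbb C$. After a translation of $\sigma$ we have $d=0$, so that
\begin{equation}\label{norm}
Y=\alpha\sigma^{2/3}+\OO(\sigma^{-4/3}),\qquad X=\tfrac49\alpha\sigma^{-1/3}+\OO(\sigma^{-7/3}).
\end{equation}

\subsection*{Convergence}
The pair
\[
\tilde X(\sigma)=e^{i\pi/3}X(e^{i\pi}\sigma),\qquad\tilde Y(\sigma)=e^{-2i\pi/3}Y(e^{i\pi}\sigma)
\]
also satisfies \eqref{Hill} and \eqref{norm}. The opening of the sector exceeds $\pi$, so both pairs are defined on a sector around $\arg\sigma=-\pi/2$. Let $(\hat X,\hat Y)$ be their difference. Then $\hat Y=\OO(\sigma^{-n})$ and $\hat X=\OO(\sigma^{-n-1})$ with $n=4/3$. If this holds for some $n\ge4/3$, then subtracting the equations gives
\[
3\hat X=2\hat Y'+\OO(\sigma^{-n-3}),\qquad\hat Y''-\tfrac49\sigma^{-2}\hat Y=\OO(\sigma^{-n-4}).
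\]
It therefore also holds for $n+2$, and the difference decays faster than any power.

On the ray $\sigma=-it$, the vector $V=(\hat X,\hat Y,\hat X',\hat Y')$ solves a linear system $V'=(M_0+\OO(t^{-2}))V$, where $M_0$ is constant with eigenvalues $0,0,\pm1$. Since $\|e^{itM_0}\|\le C(1+|t|)$, variation of constants from infinity gives
\[
|V(-it)|\le C\int_t^\infty|V(-i\tilde t)|\,\frac{d\tilde t}{\tilde t}.
\]
Thus $\sup t^n|V|\le(C/n)\sup t^n|V|$, and choosing $n>C$ shows that $V=0$.

Consequently, the bounded functions $\sigma^{1/3}X$ and $\sigma^{-2/3}Y$ are invariant under $\sigma\mapsto e^{i\pi}\sigma$. They are therefore holomorphic functions of $\sigma^{-2}$ near $0$.

\subsection*{Divergence}
Put $P=2X-Y'$ and $Q=Y'-X$. Then $X=P+Q$, and \eqref{Hill} gives
\begin{equation}\label{pos}
Y'=P+2Q,\qquad-P'=\frac Y{\varrho^3},\qquad Q=Q''+P+\frac{P+3Q}{\varrho^3}+\frac{3X(XY'-YX')}{\varrho^5}.
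\end{equation}
The last equation follows from $Q=Q''+P+P''-X/\varrho^3$ and $P''=2Y'/\varrho^3+3X(XY'-YX')/\varrho^5$. We have convergent expansions
\[
P=\sum_{n\ge0}P_n\sigma^{-1/3-2n},\qquad Q=\sum_{n\ge0}Q_n\sigma^{-1/3-2n},\qquad Y=\sigma^{2/3}\Big(\alpha-\sum_{n\ge1}Y_n\sigma^{-2n}\Big),
\]
with $P_0=Q_0=\frac29\alpha>0$.

The coefficients of $X$, $-X'$, $Y'$ and $1/Y$ are polynomials in the $P_j,Q_j,Y_j$ with nonnegative coefficients. So are those of $1/\varrho^3$, $1/\varrho^5$, $Y/\varrho^3$ and $Y/\varrho^5$, because each of these is a negative power of $Y$ times a negative power of $1-X^2/Y^2$. For $n\ge1$, \eqref{pos} therefore gives
\begin{gather*}
(2n-\tfrac23)Y_n=P_n+2Q_n,\qquad(2n+\tfrac13)P_n=\tfrac4{27}Y_n+p_n,\\
Q_n=P_n+(2n-\tfrac53)(2n-\tfrac23)Q_{n-1}+q_n.
\end{gather*}
Here $p_n$ and $q_n$ are polynomials with nonnegative coefficients in the $P_j,Q_j,Y_j$ with $j<n$. Suppose that the latter are all positive. Then $Q_n-P_n>0$, and
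\[
\Big[(2n+\tfrac13)(2n-\tfrac23)-\tfrac49\Big]P_n=\tfrac8{27}(Q_n-P_n)+(2n-\tfrac23)p_n>0.
\]
The bracket is positive, so $P_n,Q_n,Y_n>0$. By induction, $Q_n\ge(2n-\frac53)(2n-\frac23)Q_{n-1}$ for all $n\ge1$, that is,
\[
Q_n\ge Q_0\prod_{j=0}^{2n-1}\big(j+\tfrac13\big).
\]
This contradicts the convergence of the series for $Q$. \qed

\end{document}
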